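\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\usepackage[T1]{fontenc}

\newcommand{\hthree}{{\mathbb H}^3}
\newcommand{\area}{\operatorname{area}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\A}{{\mathcal A}}
\def\eproof{$\Box$ \medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{\bf \Large Normal flows, mountain passes, and embedded Bryant
surfaces in closed hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Bryant surface in a hyperbolic 3-manifold is a surface of constant mean
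curvature one. We show that every closed orientable hyperbolic 3-manifold
contains a closed embedded Bryant surface, which solves a problem of
Rosenberg. The surface has Morse index one and bounds a handlebody, and its
genus is two or three, whatever the topology of the ambient manifold. More
generally we find an embedded surface of genus at most three for each mean
curvature $H\ge 1$, and we observe that no universal bound on the genus is
possible for any $H<1$. The existence theorem also holds in closed
Riemannian manifolds of dimension $3\le n+1\le 7$ with $\Ric>-nH^2$.
\end{abstract}

\section{Introduction}

Among surfaces of constant mean curvature in hyperbolic space, those with
the mean curvature of a horosphere have a special place. Bryant
\cite{Bryant} showed that they are described by holomorphic data, as minimal
surfaces in Euclidean space are, and there is now a large supply of complete
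examples in $\hthree$. Much less is known in compact quotients, where the
holonomy of the data must lie in a given lattice. In Rubinstein's list of
problems on 3-manifolds, Rosenberg asks for a proof that every closed or
complete finite volume hyperbolic 3-manifold has an embedded closed Bryant
surface \cite[Problem 5]{Rubinstein}. If the manifold has a cusp then a
horospherical cross-section is such a surface, so the problem concerns closed
manifolds.

In this paper we solve Rosenberg's problem and control the topology of the
solution. Our manifolds are connected and orientable, and mean curvature is
the average of the principal curvatures.

\begin{theorem}\label{bryant}
Every closed hyperbolic 3-manifold contains a closed, connected, embedded
surface of constant mean curvature one. The surface can be chosen to have
Morse index one and to bound a handlebody of genus two or three.
\end{theorem}

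It is natural to look for such a surface among the boundaries of
isoperimetric regions, and this is the approach suggested in
\cite{Rubinstein}. These boundaries are embedded, but their mean curvature
can jump as the volume varies, and nothing forces it to take the value one.
We prescribe the mean curvature from the outset by using the functional
$$\A(E)=\area(\partial E)-nH\vol(E)$$
on subsets of an $(n+1)$-manifold. The min-max theory of Zhou and Zhu
\cite{ZZ1} gives a critical point of $\A$ whose boundary is smooth but may
touch itself. The issue is to rule out the touching, and we do so under a
curvature hypothesis that includes the case of Bryant surfaces.

\begin{theorem}\label{general}
Let $M$ be a closed Riemannian manifold of dimension $3\le n+1\le 7$ and let
$H>0$. Assume that
\begin{equation}\tag{$*$}
\Ric>-nH^2,\qquad\mbox{or}\qquad M \mbox{ is hyperbolic and } H=1.
\end{equation}
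Then there is a domain $\Omega\subset M$ whose boundary is a closed,
connected, embedded hypersurface of constant mean curvature $H$ and Morse
index one. It minimizes $\A$ among all domains with almost embedded boundary
of mean curvature $H$.
\end{theorem}

For a domain bounded by a Bryant surface we have $\A=-2W$, where
$W=\vol-\frac12\int H\,da$ is the expression that defines the $W$-volume of
Krasnov and Schlenker \cite{KS}. The handlebody of Theorem \ref{bryant} is
thus a Bryant domain of largest $W$-volume.

Its genus does not depend on the Heegaard genus, the volume or the
injectivity radius of the manifold. In this respect $H=1$ is an exact
threshold.

\begin{theorem}\label{threshold}
Let $H\ge 0$.
\begin{enumerate}
\item If $H\ge1$ then every closed hyperbolic 3-manifold contains an embedded
handlebody of genus at most three whose boundary has constant mean curvature
$H$ and Morse index one.
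\item If $H<1$ then for every $g_0$, every closed hyperbolic 3-manifold has a
finite cover in which all closed orientable immersed surfaces of constant
mean curvature $H$ have genus greater than $g_0$.
\end{enumerate}
\end{theorem}

There is a substantial body of earlier work on the existence question. For
very large $H$, embedded solutions are found by perturbing small geodesic
spheres (see Ye \cite{Ye} and Pacard-Xu \cite{PX}). For all $H>0$, almost
embedded solutions were constructed by Zhou-Zhu \cite{ZZ1} and, through the
Allen-Cahn equation, by Bellettini-Wickramasekera \cite{BWi}. Recently
Gaia-Li \cite{GL} obtained, for almost every $H$, possibly branched immersions
whose genus is controlled by the Heegaard genus. The result closest to ours is
due to Bellettini-Workman \cite{BWo}, who proved that the Allen-Cahn min-max
hypersurface is embedded when the Ricci curvature is positive. In dimensions
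at most seven, Theorem \ref{general} lowers the curvature bound needed for an
embedded solution from $0$ to $-nH^2$. We do not address the existence of
embedded surfaces with $0<H<1$ in a hyperbolic manifold.

Several of our tools have precedents. The use of parallel hypersurfaces as an
optimal sweepout goes back to work of Marques-Neves \cite{MN} and Zhou
\cite{Zhou} on minimal hypersurfaces in positive curvature. The idea that a
touching point allows one to steer such a sweepout around its top is from
\cite{BWo}. Here we carry it out directly for sets of finite perimeter, where
it is short. The bound on the genus combines the index with the eigenvalue
method of Hersch and Yang-Yau, which Ritor\'e-Ros \cite{RR} applied to
surfaces of constant mean curvature. What makes these tools available in a
negatively curved manifold is the observation that, once $H\geq 1$, the normal
flow lowers $\A$ in both directions. In the borderline case $H=1$ the decrease
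is strict because a closed hyperbolic manifold contains no closed horosphere.

\paragraph{Outline.}
In Section 2 we recall the min-max theorem and estimate $\A$ along two kinds
of deformation of a critical domain: the normal flow for all time
(Proposition \ref{flow}) and small normal graphs, which may overlap
(Proposition \ref{graphs}). In Section 3 we use these to show that the min-max
domain has no touching points and has index one, which proves Theorem
\ref{general}. In Section 4 we specialize to hyperbolic 3-manifolds and prove
Theorems \ref{bryant} and \ref{threshold}.

\section{Domains of constant mean curvature}

In this section and the next, $M$ and $H$ are as in Theorem \ref{general} and
$h=nH$. For a set $E$ of finite perimeter $P(E)$ we write
$$\A(E)=P(E)-h\vol(E).$$
Sets that differ by a null set are identified.

\subsection{Almost embedded boundaries}

An open set $\Omega\subset M$ is an {\em $H$-domain} if $\partial\Omega$ is
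the image of a smooth immersion $\iota\colon\Sigma\to M$ of a non-empty closed
$n$-manifold, with a unit normal field $\nu$ whose shape operator
$B=\nabla\nu$ has trace $h$, and if each $p\in\partial\Omega$ is the center of
a coordinate cylinder $N=\{(z,y): |z|<R,\ |y|<R\}$ of one of two types.
\begin{itemize}
\item The set $\iota^{-1}(N)$ is one disk, which is mapped diffeomorphically
to a graph $y=f(z)$, and $\Omega\cap N=\{y<f\}$.
\item The set $\iota^{-1}(N)$ is two disks, which are mapped
diffeomorphically to graphs $y=f_\pm(z)$ with $f_-\le f_+$, $f_\pm(0)=0$ and
$df_\pm(0)=0$, and
$$\Omega\cap N=\{y<f_-\}\cup\{y>f_+\}.$$
\end{itemize}
On each sheet $\nu$ points away from the part of $\Omega$ that the sheet
bounds. In the second case $p$ is a {\em touching point}. These are the almost
embedded boundaries of \cite{ZZ1}, where the maximum principle is used to
exclude all other ways in which sheets could touch.

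At a touching point the two sheets have opposite normals and $h>0$, so the
Hessian of $f_+-f_-$ is not zero. Since the zeros of $f_+-f_-$ are critical
points, the touching points lie locally in a hypersurface of $\Sigma$. In
particular they have measure zero and $P(\Omega)=\area(\Sigma)$.

The second variation of $\A$ at $\Omega$ is the quadratic form
$$Q(\psi)=\int_\Sigma\left(|\nabla\psi|^2-V\psi^2\right)da,
\qquad V=|B|^2+\Ric(\nu,\nu).$$
The {\em Morse index} is the index of $Q$ on $C^\infty(\Sigma)$, with no
constraint on the volume.

\begin{lemma}\label{potential}
We have $V\ge0$, and $V$ does not vanish identically on any component of
$\Sigma$.
\end{lemma}

{\bf Proof:} If $B^\circ$ is the traceless part of $B$ then
$$V=|B^\circ|^2+nH^2+\Ric(\nu,\nu).$$
This is positive in the first case of $(*)$. In the second case
$V=|B^\circ|^2$. If it vanishes on a component, then the universal cover of
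that component is a complete umbilic hypersurface of ${\mathbb H}^{n+1}$ with
principal curvatures one, and so is a horosphere. As the component is compact,
a non-trivial element of $\pi_1(M)$ preserves this horosphere. Such an element
is parabolic, which is impossible when $M$ is closed. \eproof

\subsection{The width}

A {\em path} is a map $t\mapsto E_t$ from a compact interval to sets of finite
perimeter that is continuous in $L^1$ and has $\sup_t P(E_t)<\infty$. A {\em
sweepout} is a path from $\emptyset$ to $M$. The {\em width} is
$$w=\inf_{(E_t)}\ \sup_t\A(E_t),$$
where the infimum is over all sweepouts. The following is all that we need
from min-max theory. It does not use $(*)$.

\begin{theorem}{(Zhou-Zhu \cite{ZZ1,ZZ2}, Zhou \cite{Zhou})}\label{minmax}
There is an $H$-domain $\Omega$ with $\A(\Omega)\le w$.
\end{theorem}

We indicate how this statement is assembled. Zhou and Zhu define a width using
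discrete Almgren-Pitts sweepouts in the homotopy class determined by the
fundamental class of $M$. They show that it is positive and that it equals
$\A(\Omega)$ for a domain whose boundary is smooth, almost embedded, of
multiplicity one and of mean curvature $H$. Zhou's discretization theorem
\cite[Theorem 5.1]{Zhou}, which has no hypothesis on concentration of mass,
approximates any sweepout in our sense by discrete sweepouts in this class. The
error in $L^1$, and the excess of perimeter over that at nearby parameter
values, tend to zero. Hence the discrete width is at most $w$.

\subsection{The normal flow}

Fix an $H$-domain $\Omega$. Let $d$ be the signed distance to
$\partial\Omega$, negative in $\Omega$, and put
$$\Omega_t=\{d<t\}.$$
Then $\Omega_0=\Omega$, and for $T$ large $\Omega_{-T}=\emptyset$ and
$\Omega_T=M$. Let $\Phi(x,t)=\exp_{\iota(x)}(t\nu(x))$ and let $J(x,t)$ be the
Jacobian of $\Phi$, so that $J(x,0)=1$. The next estimate is of
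Heintze-Karcher type \cite{HK}.

\begin{prop}\label{flow}
The sets $\Omega_t$, $|t|\le T$, form a sweepout, and for every $\delta>0$
$$\sup_{|t|\ge\delta}\A(\Omega_t)<\A(\Omega).$$
\end{prop}

{\bf Proof:} For $x\in\Sigma$ the set of $t$ with $d(\Phi(x,t))=t$ is a
compact interval $[c_-(x),c_+(x)]$ containing $0$. A shortest segment from a
point to $\partial\Omega$ is normal to a sheet, so every point with $d=t$ is
$\Phi(x,t)$ for some $x$ with $c_-(x)\le t\le c_+(x)$. (If the segment ends at
a touching point then it lies in $\Omega$, and we take the sheet that bounds
the side containing it.) A minimizing segment cannot be prolonged past a focal
point, or past a point reached by a second minimizing segment. Therefore $\Phi$
is injective and $J>0$ on
$$\{(x,t): c_-(x)<t<c_+(x),\ t\neq0\}.$$
The image of this set has full measure, because the graphs of $c_\pm$ are null
sets.

Let $j(x,t)$ be $J(x,t)$ if $c_-(x)\le t\le c_+(x)$ and $0$ otherwise. The
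topological boundary of $\Omega_t$ lies in $\{d=t\}$, so the area formula gives
$$P(\Omega_t)\le\int_\Sigma j(x,t)\,da,\qquad
\vol(\Omega_t)-\vol(\Omega)=\int_\Sigma\int_0^t j(x,s)\,ds\,da.$$
It follows that $t\mapsto\Omega_t$ is a sweepout and that
\begin{equation}\label{b}
\A(\Omega_t)-\A(\Omega)\le\int_\Sigma b(x,t)\,da,\qquad
b(x,t)=j(x,t)-1-h\int_0^tj(x,s)\,ds.
\end{equation}

We claim that $b(x,t)$ does not increase as $t$ moves away from $0$ in either
direction. On $(c_-(x),c_+(x))$ let $m=\partial_t\log J$, which is the trace of
the shape operator $B_t$ of the parallel hypersurface. Then $m(x,0)=h$. By
$(*)$ we have $\Ric\ge-h^2/n$, so the Riccati equation gives
$$\partial_t m=-|B_t|^2-\Ric(\partial_t,\partial_t)
\le-\frac{m+h}{n}\,(m-h).$$
Thus $(m-h)\exp\left(\frac1n\int_0^t(m+h)\right)$ is non-increasing, and so
$m\le h$ for $t\ge0$ and $m\ge h$ for $t\le0$. Since $\partial_tb=(m-h)J$, the
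claim holds on $[c_-(x),c_+(x)]$. When $t$ passes $c_\pm(x)$, the function $b$
drops by $J(x,c_\pm(x))\ge0$ and is constant afterwards. This proves the claim.
In particular $b\le0$, since $b(x,0)=0$.

By Lemma \ref{potential} there is a non-empty open set $U\subset\Sigma$ on
which $V>0$ and whose image contains no touching point. For $x\in U$ we have
$c_-(x)<0<c_+(x)$ and $\partial_tm(x,0)=-V(x)<0$, so $b(x,t)<0$ for all
$t\ne0$. The integral in \eqref{b} is therefore negative at $t=\pm\delta$, and
it does not increase beyond these values. \eproof

\begin{cor}\label{detour}
Every $H$-domain satisfies $w\le\A(\Omega)$. If for some $\delta>0$ there is a
path from $\Omega_{-\delta}$ to $\Omega_\delta$ along which
$\sup\A<\A(\Omega)$, then $w<\A(\Omega)$.
\end{cor}

{\bf Proof:} For the first statement use the sweepout $\Omega_t$. For the
second, replace the part of it with $|t|\le\delta$ by the given path. \eproof

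\subsection{Normal graphs}

We also need to move $\partial\Omega$ by a non-constant amount. At a touching
point an outward motion makes the sheets cross, so some care is needed. We
first count points with multiplicity and then discard the overlap.

Choose $\epsilon>0$ so that $\Phi$ is a local diffeomorphism on
$\Sigma\times[-\epsilon,\epsilon]$. For $\psi\in C^\infty(\Sigma)$ with
$\|\psi\|_\infty<\epsilon$ define an integer valued function on $M$ by
\begin{align*}
u_\psi(q)={\bf 1}_\Omega(q)&+\#\{(x,t): 0<t<\psi(x),\ \Phi(x,t)=q\}\\
&-\#\{(x,t): \psi(x)<t<0,\ \Phi(x,t)=q\},
\end{align*}
and let
$$E(\psi)=\{u_\psi\ge1\}.$$

\begin{prop}\label{graphs}
After decreasing $\epsilon$ the following hold.
\begin{enumerate}
\item If $\psi_t$ is a $C^1$-continuous family with
$\|\psi_t\|_\infty<\epsilon$ then $E(\psi_t)$ is a path.
\item If $\psi$ is the constant $s$ then $E(\psi)=\Omega_s$.
\item As $s\to0$, uniformly for $\psi$ in a $C^1$-bounded set,
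$$\A(E(s\psi))\le\A(\Omega)+\frac{s^2}2\,Q(\psi)+O(|s|^3).$$
\end{enumerate}
\end{prop}

{\bf Proof:} Let $\iota_\psi(x)=\Phi(x,\psi(x))$. Apply the divergence theorem
on $\Omega$, and on the region between the graphs of $0$ and $\psi$ in
$\Sigma\times(-\epsilon,\epsilon)$ with the pulled back metric. The terms on
$\iota(\Sigma)$ cancel, and we find that $\int_Mu_\psi\dv X$ is the flux of $X$
through $\iota_\psi$ for every vector field $X$. Hence
$$|Du_\psi|(M)\le\area(\iota_\psi),\qquad
\int_Mu_\psi=\vol(\Omega)+\int_\Sigma\int_0^{\psi(x)}J(x,t)\,dt\,da.$$
By the coarea formula
\begin{equation}\label{coarea}
|Du_\psi|(M)=\sum_{k\ge1}P(\{u_\psi\ge k\})+\sum_{k\le-1}P(\{u_\psi\le k\}).
\end{equation}
In particular $P(E(\psi))\le\area(\iota_\psi)$. We also have
$$\|{\bf 1}_{E(\psi)}-{\bf 1}_{E(\psi')}\|_{L^1}
\le\|u_\psi-u_{\psi'}\|_{L^1}\le C\|\psi-\psi'\|_\infty,$$
and (1) follows.

For (2), ignore the null sets $\{d=0\}$ and $\{d=s\}$. A point $q$ with $d(q)$
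between $0$ and $s$ has the form $\Phi(x,d(q))$, so $u_s(q)\ge1$ if $s>0$ and
$u_s(q)\le0$ if $s<0$. Suppose $s>0$. Then $u_s\ge 1$ on $\Omega$ and $u_s=0$
on $\{d>s\}$. Suppose $s<0$. Then $u_s\le0$ outside $\Omega$ and $u_s=1$ on
$\{d<s\}$. In both cases $E(s)=\{d<s\}$.

For (3), put
$$a(\psi)=\area(\iota_\psi)-h\int_Mu_\psi.$$
This is the integral over $\Sigma$ of a smooth function of $x$, $\psi$ and
$\nabla\psi$, plus a constant. The usual first and second variation formulas
give
$$a(s\psi)=\A(\Omega)+\frac{s^2}2Q(\psi)+O(|s|^3)$$
with the stated uniformity. It remains to see that $\A(E(\psi))\le a(\psi)$.
Decompose $\int u_\psi$ by levels as in \eqref{coarea}. The levels $k\le -1$
contribute non-negative terms to $a(\psi)$, so
$$a(\psi)\ge\A(E(\psi))+\sum_{k\ge2}\A(\{u_\psi\ge k\}).$$
The sets in the sum lie in the $\epsilon$-neighborhood of $\partial\Omega$,
whose volume tends to zero with $\epsilon$. Sets $F$ of small volume satisfy
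the isoperimetric inequality $P(F)\ge c\vol(F)^{n/(n+1)}$, and therefore
$\A(F)\ge0$. Thus every term of the sum is non-negative when $\epsilon$ is
small. \eproof

\section{The min-max domain}

Let $\Omega$ now be the $H$-domain of Theorem \ref{minmax}. By Corollary
\ref{detour} we have $\A(\Omega)=w$, so $\Omega$ minimizes $\A$ among
$H$-domains. Moreover:
\begin{quote}
$(\dagger)$\quad there is no $\delta>0$ for which $\Omega_{-\delta}$ can be
joined to $\Omega_\delta$ by a path with $\sup\A<\A(\Omega)$.
\end{quote}
By Lemma \ref{potential} we have $Q(1)=-\int_\Sigma V\,da<0$, so the normal
flow lowers $\A$ to second order. We will see that any second way of lowering
$\A$ contradicts $(\dagger)$.

\subsection{Touching points}

\begin{prop}\label{embedded}
The boundary of $\Omega$ is embedded.
\end{prop}

{\bf Proof:} Suppose that $p$ is a touching point, with preimages
$x_1,x_2\in\Sigma$. We will build two deformations with disjoint supports, one
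away from $p$ and one near $p$.

The form $Q$ is continuous on the Sobolev space $W^{1,2}(\Sigma)$, so there is
a ball about the constant function $1$ on which $Q\le Q(1)/2$. Points have zero
capacity because $n\ge2$, so this ball contains a smooth function $\varphi$
that vanishes near $x_1$ and $x_2$. It then contains all of the functions
$$\varphi_\lambda=(1-\lambda)\varphi+\lambda,\qquad 0\le\lambda\le1.$$
By Proposition \ref{graphs} there are $\delta,\eta>0$ such that
\begin{equation}\label{away}
\A(E(s\varphi_\lambda))\le\A(\Omega)-\eta s^2
\qquad\mbox{for } |s|\le\delta,\ 0\le\lambda\le1.
\end{equation}
The compact set $\iota(\supp\varphi)$ does not contain $p$. Shrink the
coordinate cylinder $N$ about $p$ so that it has positive distance from this
set, and then decrease $\delta$. We obtain
$$E(s\varphi)\cap N=\Omega\cap N\qquad\mbox{for } |s|\le\delta.$$

Near $p$ we fill in the gap between the two sheets. For small $r\ge0$ let
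$$G_r=\{(z,y): |z|<r,\ f_-(z)\le y\le f_+(z)\},$$
and let $E$ be any set of finite perimeter that agrees with $\Omega$ in $N$.
Adding $G_r$ to $E$ does not decrease the volume. It removes from the boundary
the two sheets over $\{|z|<r\}$, which have area at least $cr^n$ for some
$c>0$. It adds only the part of the cylinder $\{|z|=r\}$ between the sheets.
Since $f_+-f_-=O(|z|^2)$, this part has area $O(r^{n+1})$. Hence there is an
$r_0>0$, independent of $E$, such that
\begin{equation}\label{near}
\A(E\cup G_r)\le\A(E)-\frac c2\,r^n\qquad\mbox{for } 0\le r\le r_0.
\end{equation}

Now concatenate the following five paths:
\begin{enumerate}
\item $E(-\delta\varphi_\lambda)$, as $\lambda$ goes from $1$ to $0$;
\item $E(-\delta\varphi)\cup G_r$, as $r$ goes from $0$ to $r_0$;
\item $E(s\varphi)\cup G_{r_0}$, as $s$ goes from $-\delta$ to $\delta$;
\item $E(\delta\varphi)\cup G_r$, as $r$ goes from $r_0$ to $0$;
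\item $E(\delta\varphi_\lambda)$, as $\lambda$ goes from $0$ to $1$.
\end{enumerate}
By Proposition \ref{graphs} the result is a path from $\Omega_{-\delta}$ to
$\Omega_\delta$. By \eqref{away} and \eqref{near}, we have
$\A\le\A(\Omega)-cr_0^n/2$ on the third piece and
$\A\le\A(\Omega)-\eta\delta^2$ on the other four. This contradicts
$(\dagger)$. \eproof

\subsection{The index}

\begin{prop}\label{index}
If $\psi\in C^\infty(\Sigma)$ and $\int_\Sigma V\psi\,da=0$, then
$$\int_\Sigma|\nabla\psi|^2\,da\ge\int_\Sigma V\psi^2\,da.$$
The hypersurface $\Sigma$ is connected and has Morse index one.
\end{prop}

{\bf Proof:} The condition on $\psi$ says that it is $Q$-orthogonal to the
constants. Suppose that $Q(\psi)<0$. Then the functions
$$\psi_\theta=-\cos\theta+\psi\sin\theta,\qquad 0\le\theta\le\pi,$$
satisfy
$$Q(\psi_\theta)=Q(1)\cos^2\theta+Q(\psi)\sin^2\theta
\le\max\{Q(1),Q(\psi)\}<0.$$
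By Proposition \ref{graphs}, for small $\delta$ the path
$E(\delta\psi_\theta)$ joins $\Omega_{-\delta}$ to $\Omega_\delta$ with
$\sup\A<\A(\Omega)$. This contradicts $(\dagger)$.

Thus $Q$ is non-negative on a subspace of codimension one. As $Q(1)<0$, the
index is exactly one. By Lemma \ref{potential}, $Q$ is negative definite on
the locally constant functions, so $\Sigma$ has only one component. \eproof

{\bf Proof of Theorem \ref{general}:} The domain $\Omega$ minimizes $\A$ among
$H$-domains, and Propositions \ref{embedded} and \ref{index} give the remaining
assertions. \eproof

\section{Hyperbolic 3-manifolds}

For the rest of the paper $M$ is a closed hyperbolic 3-manifold. If $H\ge1$
then $(*)$ holds, since $\Ric=-2$. In the next two subsections we assume that
$H\geq 1$ and let $\Sigma=\partial\Omega$ be the surface given by Theorem
\ref{general}. It is two-sided and hence orientable. Let $g$ be its genus.

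\subsection{The handlebody}

The following is the argument of Frankel and Lawson (see \cite{Lawson}), with a
test function adapted to negative curvature. For related statements about
surfaces of large mean curvature see Rosenberg \cite{Rosenberg}.

\begin{prop}\label{handlebody}
The closure of $\Omega$ is a handlebody.
\end{prop}

{\bf Proof:} Since $M$ and $\Sigma$ are connected, so is $\overline\Omega$. By
the loop theorem and the Poincar\'e conjecture, a compact orientable 3-manifold
with connected boundary is a handlebody if the fundamental group of its
boundary surjects onto its own. It therefore suffices to show that
$\pi_1(\Sigma)\to\pi_1(\overline\Omega)$ is onto.

If it is not, the universal cover of $\overline\Omega$ has more than one
boundary component. By cocompactness there is a shortest path
$\gamma\colon[0,\ell]\to\widetilde{\overline\Omega}$ among all paths joining
distinct components, and $\ell>0$. It is a geodesic that meets the boundary only
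at its endpoints, and does so orthogonally. Vary $\gamma$, keeping its
endpoints on the boundary, along $fe_1$ and $fe_2$, where $e_1,e_2$ is a
parallel orthonormal normal frame. The sum of the two second variations of
length is
$$0\le 2\int_0^\ell\left(f'^2+f^2\right)dt-2H\left(f(0)^2+f(\ell)^2\right).$$
Take $f(t)=\cosh(t-\ell/2)$. The right hand side becomes
$$4\cosh(\ell/2)\left(\sinh(\ell/2)-H\cosh(\ell/2)\right),$$
which is negative because $H\ge1$. This is a contradiction. \eproof

\subsection{The genus}

Let $\Lambda(g)$ be the supremum of $\lambda_1\cdot\area$ over all smooth
metrics on the closed orientable surface of genus $g$, where $\lambda_1$ is the
first non-zero eigenvalue of the Laplacian.

\begin{theorem}{(Yang-Yau \cite{YY}, El Soufi-Ilias \cite{EI}, Karpukhin
\cite{Karpukhin})}\label{yangyau}
We have
$$\Lambda(g)\le8\pi\left\lfloor\frac{g+3}2\right\rfloor,$$
and the inequality is strict when $g\ge3$.
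\end{theorem}

The strictness is Karpukhin's theorem. We need it only when $H=1$, where the
non-strict inequality would give $g\le5$.

\begin{prop}\label{genus}
We have $g\le3$. If $H=1$ then $g\ge2$.
\end{prop}

{\bf Proof:} Write the principal curvatures as $H\pm\mu$. The Gauss curvature
is $K=H^2-1-\mu^2$, and
$$V=2H^2+2\mu^2-2=4(H^2-1)-2K.$$
By Gauss-Bonnet,
\begin{equation}\label{gb}
\int_\Sigma V\,da=4(H^2-1)\area(\Sigma)+8\pi(g-1).
\end{equation}
The left hand side is positive by Lemma \ref{potential}, so $g\ge2$ when $H=1$.

For the upper bound, multiply the induced metric by $V+\tau$, where $\tau>0$.
Given a function $f$, let $\bar f$ be its mean with respect to $V\,da$. By
Proposition \ref{index} applied to $f-\bar f$, and the Poincar\'e inequality on
the connected surface $\Sigma$,
$$\int_\Sigma(V+\tau)(f-\bar f)^2\,da\le(1+C\tau)\int_\Sigma|\nabla f|^2\,da,$$
where $C$ does not depend on $f$ or $\tau$. The Dirichlet integral is
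conformally invariant, so the new metric has $\lambda_1\ge(1+C\tau)^{-1}$. Its
area is at least $\int_\Sigma V\,da$. Letting $\tau\to0$ and using \eqref{gb},
we get
$$8\pi(g-1)\le\int_\Sigma V\,da\le\Lambda(g).$$
If $g\ge4$ then $g-1\ge\lfloor(g+3)/2\rfloor$, which contradicts Theorem
\ref{yangyau}. \eproof

{\bf Proof of Theorem \ref{bryant}:} Apply Theorem \ref{general} with $H=1$,
together with Propositions \ref{handlebody} and \ref{genus}. \eproof

\subsection{Mean curvature less than one}

Below the threshold, a standard monotonicity argument shows that area grows
exponentially, and this forces the genus to be large.

\begin{prop}\label{below}
Let $0\le H<1$ and suppose that $M$ has injectivity radius $\inj(M)\ge1$. If a
closed connected orientable surface $S$ of genus $g$ is immersed in $M$ with
constant mean curvature $H$, then
$$g-1\ge\frac{1-H^2}{8\pi}\,e^{(1-H^2)(\inj(M)-1)}.$$
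\end{prop}

{\bf Proof:} Let $\rho$ be the distance in $M$ from a point in the image of
$S$. For $t<\inj(M)$ let $\alpha(t)$ be the area of $\{\rho<t\}\subset S$. On
this region put $\sigma=\langle\nabla\rho,\nu\rangle$, so that $|\sigma|\le1$.
The Laplacian of $S$ satisfies
\begin{align*}
\Delta\cosh\rho&=2\cosh\rho-2H\sigma\sinh\rho\ \ge\ 2e^{-\rho},\\
\Delta\rho&=(1+\sigma^2)\coth\rho-2H\sigma\ \ge\ 1-H^2.
\end{align*}
Integrate these over $\{\rho<t\}$ and use the divergence theorem and the coarea
formula. For almost every $t$ we obtain
$$\alpha'(t)\ge2(\coth t-1)\,\alpha(t)
\qquad\mbox{and}\qquad\alpha'(t)\ge(1-H^2)\,\alpha(t).$$
Since $\alpha$ is non-decreasing, these inequalities can be integrated. By the
first, $\alpha(t)/(e^{-2t}\sinh^2t)$ is non-decreasing. Its limit at $0$ is at
least $\pi$, so $\alpha(1)\ge\pi e^{-2}\sinh^2(1)>1/2$. The second then gives
$$\area(S)\ge\frac12\,e^{(1-H^2)(\inj(M)-1)}.$$
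Finally $K\le H^2-1$, so $4\pi(g-1)\ge(1-H^2)\area(S)$. \eproof

{\bf Proof of Theorem \ref{threshold}:} The first statement follows from
Theorem \ref{general} and Propositions \ref{handlebody} and \ref{genus}. The
group $\pi_1(M)$ is residually finite, so $M$ has finite covers of arbitrarily
large injectivity radius. The second statement then follows from Proposition
\ref{below}. \eproof

\begin{thebibliography}{99}

\bibitem{BWi} C. Bellettini and N. Wickramasekera, The inhomogeneous
Allen-Cahn equation and the existence of prescribed-mean-curvature
hypersurfaces, arXiv:2010.05847.

\bibitem{BWo} C. Bellettini and M. Workman, Embeddedness of min-max CMC
hypersurfaces in manifolds with positive Ricci curvature, {\em NoDEA Nonlinear
Differential Equations Appl.} {\bf 31} (2024).

\bibitem{Bryant} R. Bryant, Surfaces of mean curvature one in hyperbolic
space, {\em Ast\'erisque} {\bf 154--155} (1987), 321--347.

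\bibitem{EI} A. El Soufi and S. Ilias, Le volume conforme et ses applications
d'apr\`es Li et Yau, {\em S\'eminaire de Th\'eorie Spectrale et G\'eom\'etrie},
Grenoble, 1983--1984.

\bibitem{GL} F. Gaia and X. Li, Existence of constant mean curvature surfaces
with controlled topology in 3-manifolds, arXiv:2602.16635.

\bibitem{HK} E. Heintze and H. Karcher, A general comparison theorem with
applications to volume estimates for submanifolds, {\em Ann. Sci. \'Ecole Norm.
Sup.} {\bf 11} (1978), 451--470.

\bibitem{Karpukhin} M. Karpukhin, On the Yang-Yau inequality for the first
Laplace eigenvalue, {\em Geom. Funct. Anal.} {\bf 29} (2019), 1864--1885.

\bibitem{KS} K. Krasnov and J.-M. Schlenker, On the renormalized volume of
hyperbolic 3-manifolds, {\em Comm. Math. Phys.} {\bf 279} (2008), 637--668.

\bibitem{Lawson} H. B. Lawson, The unknottedness of minimal embeddings, {\em
Invent. Math.} {\bf 11} (1970), 183--187.

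\bibitem{MN} F. C. Marques and A. Neves, Rigidity of min-max minimal spheres
in three-manifolds, {\em Duke Math. J.} {\bf 161} (2012), 2725--2752.

\bibitem{PX} F. Pacard and X. Xu, Constant mean curvature spheres in
Riemannian manifolds, {\em Manuscripta Math.} {\bf 128} (2009), 275--295.

\bibitem{RR} M. Ritor\'e and A. Ros, Stable constant mean curvature tori and
the isoperimetric problem in three space forms, {\em Comment. Math. Helv.}
{\bf 67} (1992), 293--305.

\bibitem{Rosenberg} H. Rosenberg, Constant mean curvature surfaces in
homogeneously regular 3-manifolds, {\em Bull. Austral. Math. Soc.} {\bf 74}
(2006), 227--238.

\bibitem{Rubinstein} J. H. Rubinstein, Problems around 3-manifolds, {\em Geom.
Topol. Monogr.} {\bf 12} (2007), 285--298.

\bibitem{YY} P. Yang and S.-T. Yau, Eigenvalues of the Laplacian of compact
Riemann surfaces and minimal submanifolds, {\em Ann. Scuola Norm. Sup. Pisa Cl.
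Sci.} {\bf 7} (1980), 55--63.

\bibitem{Ye} R. Ye, Foliation by constant mean curvature spheres, {\em Pacific
J. Math.} {\bf 147} (1991), 381--396.

\bibitem{Zhou} X. Zhou, Min-max hypersurface in manifold of positive Ricci
curvature, {\em J. Differential Geom.} {\bf 105} (2017), 291--343.

\bibitem{ZZ1} X. Zhou and J. J. Zhu, Min-max theory for constant mean
curvature hypersurfaces, {\em Invent. Math.} {\bf 218} (2019), 441--490.

\bibitem{ZZ2} X. Zhou and J. J. Zhu, Existence of hypersurfaces with
prescribed mean curvature I -- generic min-max, {\em Camb. J. Math.} {\bf 8}
(2020), 311--362.

\end{thebibliography}
\end{document}
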